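\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\QQ}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Galois orbits of dessins d'enfants of given genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that almost all dessins d'enfants of degree $d$ and genus
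  $g$ have a Galois orbit which is larger than any fixed power of
  $d$. This holds uniformly for $g\leq(1/2-\epsilon)d$, and in
  particular for planar dessins. We also show that every nontrivial
  element of $\Gal(\Qb_p/\QQ_p)$ moves almost all of these dessins.
  The proof makes no assumption on the monodromy group or on the
  ramification indices. It combines a $p$-adic surgery on three point
  covers with a counting argument from the theory of random maps.
\end{abstract}

\section*{Introduction}

A {\em dessin} is a finite map $f:Y\to\PP^1$ over $\Qb$ which is
unramified outside $0,1,\infty$, where $Y$ is a smooth connected
projective curve. The isomorphism classes of dessins of degree $d$ and
genus $g$ form a finite set $\DD(d,g)$. They correspond to bipartite
maps with $d$ edges on the oriented surface of genus $g$. The group
$\Gal(\Qb/\QQ)$ acts on $\DD(d,g)$, and the size of the orbit of a
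dessin is the degree of its field of moduli. By Belyi's theorem
\cite{Belyi} the action on the set of all dessins is faithful. It
remains faithful on plane trees, by a theorem of Lenstra and Schneps
\cite{Schneps}, and on the dessins of any given genus \cite{GG}.

These results are proved by exhibiting special dessins, and they leave
open the question of how large the orbit of a {\em typical} dessin is.
Orbits have been computed in small degree \cite{MSSV}, and there are
many invariants which separate them, see \cite{Singh}. But invariants
of this kind bound the size of an orbit from above. The closest earlier
work on lower bounds uses bad reduction. Zapponi \cite{Zapponi} studies
the ramification at $p$ of the field of moduli of a plane tree with $p$
edges. Wewers \cite{Wewers}, building on Raynaud \cite{Raynaud}, treats
Galois covers whose degree is divisible by $p$ exactly once. As far as
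we know, it has not been shown that the proportion of planar dessins
with a quadratic field of moduli tends to zero.

\vspace{1ex} In this paper we prove that typical orbits are large. Fix
$\epsilon>0$ and suppose that $g\leq(1/2-\epsilon)d$. We show that, for
$d$ large, all but a proportion $1/L$ of the elements of $\DD(d,g)$
have at least
\[
   L \;=\; \exp\exp\Big(c\,\frac{\sqrt{\log d}}{\log\log d}\Big)
\]
Galois conjugates, where $c>0$ depends only on $\epsilon$ (Theorem
\ref{orbitthm}). The function $L$ grows faster than $\exp((\log d)^N)$,
for every $N$. We deduce this from a statement about fixed points. Let
$p$ be a prime and $\eta>0$. Then any given element $\sigma\neq1$ of
$\Gal(\Qb_p/\QQ_p)$ fixes at most a proportion $\exp(-d^{1-\eta})$ of
$\DD(d,g)$, for $d$ large (Theorem \ref{fixthm} and Corollary
\ref{fixcor}). The same bound follows for the proportion of dessins
whose field of moduli has bounded degree, or is abelian over $\QQ$, or
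is at most tamely ramified at $p$.

The model for the proof is the {\em pattern theorem} of combinatorics: a
large random map contains many copies of any given planar piece, see
for instance \cite{BGR}. If one could recognize the piece after Galois
conjugation, then the field of moduli of the map would have to be at
least as complicated as that of the piece. However, cutting and pasting
of surfaces is not compatible with the Galois action. We therefore cut
and paste $p$-adic analytic curves instead. Near a simple pole of $f$
we remove a $p$-adic disc from $Y$, and we replace it by a disc taken
from a small planar dessin. The result is again a dessin, of the same
genus. We do not know how to describe this operation on the underlying
maps. But it commutes with $\Gal(\Qb_p/\QQ_p)$, it is reversible, and
it changes the degree by a known amount. The proof of the pattern
theorem needs little more than that.

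\vspace{1ex} Why is there enough room for such an operation? The map
$f$ may be very wild at $p$, and we have no description of its stable
reduction. The point is an inequality which holds for every dessin: on
average, the inverse of $f$ at a simple pole converges on a disc of
radius $p^{-O(\log d)}$. On the other hand, Belyi's polynomial of
degree $p^s+1$ bridges a ratio of radii equal to $p^{sp^s}$. Because of
the extra factor $s$ in the exponent, a piece of degree $o(\log d)$
suffices to reach most simple poles. Pieces which are this small occur
in abundance.

The result has two limitations. First, the counting argument requires
that the number of points above $0,1,\infty$ is at least a constant
times $d$. This is the condition on $g$. It excludes the genera close
to $d/2$, where most dessins lie if the genus is not prescribed.
Second, $L$ is presumably far below the true size of a typical orbit.
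In particular, we do not prove that a typical passport consists of few
orbits.

The paper is arranged as follows. Section 1 contains the inequality for
the radii of convergence. In Section 2 we define the surgery, which we
call grafting. Section 3 collects two combinatorial estimates. In
Section 4 we bound the number of dessins fixed by an element of
$\Gal(\Qb_p/\QQ_p)$. In Section 5 we show that planar dessins of small
degree generate a very large extension of $\QQ_2$, and we deduce the
bound for the orbits.

\section{The depth of a simple pole}\label{depthsec}

Let $p$ be a prime. We write $v$ for the valuation on $\CC_p$ with
$v(p)=1$, and $|x|=p^{-v(x)}$. We fix an embedding $\Qb\subset\Qb_p$ and
regard $\Gamma_p:=\Gal(\Qb_p/\QQ_p)$ as a subgroup of $\Gal(\Qb/\QQ)$.
Base change from $\Qb$ to $\CC_p$ is an equivalence on dessins. We
therefore work over $\CC_p$, and we do not distinguish between a curve
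and the associated Berkovich space. The coordinate on the target of a
dessin is called $t$.

\begin{defn}
  Let $f:Y\to\PP^1$ be a dessin and $x\in Y$ a simple pole of $f$. The
  {\em depth} $\rho(x)$ is the infimum of the real numbers $\rho\geq0$
  such that $f$ has an analytic section over the disc
  $\{|t|>p^\rho\}\cup\{\infty\}$ which sends $\infty$ to $x$.
\end{defn}

Such a section is unique, and its image is a connected component of the
inverse image of the disc. The following inequality is a form of the
local Riemann--Hurwitz formula, cf.\ \cite{CTT}. We derive it from the
slope formula.

\begin{prop}\label{depthprop}
  Let $f:Y\to\PP^1$ be a dessin of degree $d$. Then
  \[
      \sum_x\rho(x)\;\leq\;3\,d\log_p d,
  \]
  where $x$ runs over the simple poles of $f$.
\end{prop}

\begin{proof}
  Put $S=f^{-1}(\{0,1,\infty\})$. We have $2g(Y)-2+|S|=d>0$, so the
  marked curve $(Y,S)$ has a stable model. Let $\Sigma$ be the
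  corresponding skeleton of $Y-S$, see \cite{BPR}. It has a vertex $w$
  for each component of the special fiber, an edge for each node and an
  infinite leg for each point of $S$. An edge is the skeleton of an
  open annulus, and a leg is the skeleton of a punctured open disc. Let
  $g(w)$ be the geometric genus of the component $w$ and $\val(w)$ the
  valence of $w$, legs included. By stability,
  \[
      \kappa(w)\;:=\;2g(w)-2+\val(w)\;\geq\;1.
  \]

  The function $f$ and the differential $\omega={\rm d}f/f$ have no
  zeros or poles on $Y-S$. We consider two continuous functions on
  $\Sigma$, namely
  \[
      \varphi=\log_p|f|,\qquad \psi=-\log_p\|\omega\|.
  \]
  The norm is the one defined by the relative dualizing sheaf with
  logarithmic poles at $S$. If $z$ is a coordinate on the annulus or
  disc belonging to an edge or a leg, and $\omega=h\,{\rm d}z/z$, then
  $\|\omega\|=|h|$. Both functions are affine on every edge and leg.
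  The sum of the outgoing slopes of $\varphi$ at a vertex is zero,
  \cite[Theorem 5.15]{BPR}. The sum of the outgoing slopes of $\psi$ at
  $w$ is $\kappa(w)$, cf.\ \cite[Theorem 3.2.3]{BN}. Indeed, a constant
  multiple of $\omega$ reduces to a nonzero differential $\bar\omega$
  on the normalization of the component $w$. Its divisor is supported
  at the points $q$ which correspond to edges and legs, and the
  outgoing slope of $\psi$ at such a point is $\ord_q(\bar\omega)+1$.

  On an edge or a leg we may write $f=cz^m(1+e(z))$, with $|e|<1$. Then
  $h=m+z\frac{\rm d}{{\rm d}z}\log(1+e)$. This Laurent series is
  bounded by $1$ and has constant term $m$. Hence
  \begin{equation}\label{psieq}
      0\;\leq\;\psi\;\leq\;v(m).
  \end{equation}
  On the disc belonging to a pole of $f$ the function $h$ is
  holomorphic and has no zeros, so $\psi$ is constant on that leg. On
  the leg belonging to a point above $1$ we have $\varphi=0$.

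  Let $\lambda>0$ be different from the values of $\varphi$ at the
  vertices. For a point $y\in\Sigma$ with $\varphi(y)=\lambda$, let
  $m_y>0$ be the slope of $\varphi$ at $y$ in the increasing direction.
  Since $\varphi$ is harmonic, $\sum_y m_y$ is the number of poles of
  $f$, which is $d$. By \eqref{psieq}, the function
  \[
      \Delta(\lambda)\;:=\;\sum_{\varphi(y)=\lambda}m_y\,\psi(y)
  \]
  satisfies $0\leq\Delta\leq d\log_pd$. It extends continuously to all
  $\lambda>0$, again because $\varphi$ is harmonic at each vertex. Its
  derivative is the sum of the slopes of $\psi$ at the points $y$, in
  the direction of increasing $\varphi$. Adding up the outgoing slopes
  of $\psi$ at all vertices with $\varphi(w)>\lambda$, we find
  $\Delta'(\lambda)=-\sum_{\varphi(w)>\lambda}\kappa(w)$. Integration
  gives
  \begin{equation}\label{kappaeq}
      \sum_w\kappa(w)\max(\varphi(w),0)\;\leq\;d\log_pd.
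  \end{equation}

  Let $x$ be a simple pole whose leg starts at $w$. On the open disc
  belonging to this leg, $1/f$ is holomorphic and has a single simple
  zero. Therefore $f$ maps this disc isomorphically onto
  $\{|t|>p^{\varphi(w)}\}\cup\{\infty\}$, and
  $\rho(x)\leq\max(\varphi(w),0)$. The number of legs at $w$ is at most
  $\kappa(w)+2\leq3\kappa(w)$. The proposition now follows from
  \eqref{kappaeq}.
\end{proof}

\section{Grafting}\label{graftsec}

In this section we fix a power $Q=p^s$ with $sQ\geq12$, and we put
$r=sQ-3$. The two open discs
\[
    D_0=\{|t|<p^{r+1}\},\qquad D_\infty=\{|t|>p^r\}\cup\{\infty\}
\]
cover $\PP^1$ and intersect in an annulus $A$. The points $0$ and $1$
lie in $D_0-A$. A simple pole $x$ of a dessin $Y$ is called {\em
shallow} if $\rho(x)\leq r$. In this case we have a section
$s_x:D_\infty\to Y$ through $x$. The sections through distinct shallow
poles have disjoint images.

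\begin{defn}
  A {\em scion} is a dessin $W\to\PP^1$ of genus zero, together with a
  section $s_W:D_0\to W$. We write
  \[
      B_W\;:=\;W-s_W(\{|t|\leq p^r\}).
  \]
  A {\em cell of type $W$} in a dessin $Y$ is an open immersion
  $B_W\to Y$ which commutes with the maps to $\PP^1$.
\end{defn}

The space $B_W$ is the complement of a closed disc in a projective line,
so it is an open disc. The annulus $s_W(A)$ is a neighborhood of its
end, and $|t|$ tends to $p^r$ at this end. If $W$ has degree $n$, then
$B_W$ contains $n$ poles and $n-1$ zeros, counted with multiplicity. A
scion has no nontrivial automorphisms.

Let $Y$ be a dessin of degree $d$ with a shallow pole $x$, and let $W$
be a scion of degree $n$. We define a new cover by rigid patching, as in
\cite{Harbater}. Over $D_0$ and over $D_\infty$ we take the finite covers
\[
   Y|_{D_0}\sqcup\big(W|_{D_0}-s_W(D_0)\big)
   \qquad\text{and}\qquad
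   \big(Y|_{D_\infty}-s_x(D_\infty)\big)\sqcup W|_{D_\infty}.
\]
Over $A$ we identify the component $s_x(A)$ of the first cover with the
component $s_W(A)$ of the second. All other components are common to
both. The resulting finite cover of $\PP^1$ is algebraic, by rigid GAGA
\cite[Chapter 4]{FvdP}. As a space it arises from $Y$ by replacing the
disc $s_x(D_\infty)$ with the disc $B_W$, so it is smooth and connected.
It is therefore a dessin, of degree $d+n-1$. Its ramification points are
those of $Y$ and those of $W$, so by the Riemann--Hurwitz formula it has
the same genus as $Y$. We say that it is obtained by {\em grafting $W$
onto $Y$ at $x$}. It comes with a cell of type $W$.

Conversely, suppose we are given a cell of type $W$ in a dessin $Y'$.
The image of $W|_{D_0}-s_W(D_0)$ is a union of components of $Y'|_{D_0}$,
and the image of $W|_{D_\infty}$ is a union of components of
$Y'|_{D_\infty}$. We delete the first and replace the second by a copy
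of $D_\infty$. This gives a dessin with a shallow pole. We call this
operation {\em pruning}.

Both operations are functorial, and they can be carried out at several
places at once. They are mutually inverse equivalences between dessins
with $k$ distinct shallow poles and dessins with $k$ disjoint cells of
given types. They are compatible with the action of $\Gamma_p$, because
$\Gamma_p$ acts on $\CC_p$ by isometries and preserves $D_0$ and
$D_\infty$.

\begin{lem}\label{disjointlem}
  Let $W$ and $W'$ be scions of the same degree $n$, and let $Y$ be a
  dessin of degree $>2n$. Let $\iota:B_W\to Y$ and $\iota':B_{W'}\to Y$
  be cells whose images meet. Then there is an isomorphism of scions
  $W'\cong W$ which identifies $\iota'$ with $\iota$.
\end{lem}

\begin{proof}
  The images $U$ and $U'$ are open discs, so each has exactly one
  boundary point in $Y$, \cite[\S 3]{BPR}. Call these points $b$ and
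  $b'$. If $b\in U'$ and $b'\in U$, then $U\cup U'$ is open and closed,
  hence equal to $Y$. This is impossible, since $U\cup U'$ contains at
  most $2n$ poles of $f$. So we may assume that $b\notin U'$. Since
  $U'$ is connected and meets $U$, we get $U'\subset U$.

  Choose a coordinate $z$ such that $U=\{|z|<1\}$ and
  $U'=\{|z|<\beta\}$. The two discs contain the same numbers of zeros
  and of poles. Hence all zeros and poles in $U$ lie in a closed disc
  $\{|z|\leq\beta_0\}$ with $\beta_0<\beta$, and $|f|=c/|z|$ for
  $\beta_0<|z|<1$. At the end of either disc $|f|$ tends to $p^r$. It
  follows that $c=c/\beta$, so $U'=U$.

  We obtain an isomorphism $\phi=\iota^{-1}\iota':B_{W'}\to B_W$ over
  $\PP^1$. It maps the end to the end. Therefore $\phi\circ s_{W'}=s_W$
  on an annulus $\{p^r<|t|<R\}$. The same formula over $\{|t|<R\}$
  extends $\phi$ to an isomorphism of scions.
\end{proof}

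A {\em rooted planar dessin} is a dessin of genus zero together with a
simple pole. The next proposition shows that all small rooted planar
dessins can be encoded by scions.

\begin{prop}\label{scionprop}
  Let $m\leq Q/4$. There is an injective and $\Gamma_p$-equivariant map
  $E\mapsto W(E)$ from isomorphism classes of rooted planar dessins of
  degree $m$ to isomorphism classes of scions of degree $m+2Q+1$.
\end{prop}

\begin{proof}
  Put $u=(Q+1)^{Q+1}/Q^Q$, so that $|u|=p^{sQ}$. Belyi's polynomial
  $P(z)=z(1-z/u)^Q$ has the finite critical values $P(u)=0$ and
  $P(u/(Q+1))=1$. The only finite critical value of $4uz(1-z)$ is $u$.
  Therefore
  \[
      G(z)\;:=\;P\big(4uz(1-z)\big)\;\in\;\QQ[z]
  \]
  is a dessin of degree $2Q+2$. It maps each of the discs $\{|z|<1\}$
  and $\{|z-1|<1\}$ isomorphically onto $\{|t|<|4u|\}$, and this disc
  contains $D_0$. We obtain two sections $s_0$ and $s_1$ of $G$ over
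  $D_0$. They have disjoint images and are defined over $\QQ_p$. Let
  $G_1$ denote the scion $(G,s_1)$.

  Let $E$ be a rooted planar dessin of degree $m$, with root $x$. By
  Proposition \ref{depthprop} we have $\rho(x)\leq3sQ/4\leq r$, so $x$
  is shallow. Let $W(E)$ be the dessin obtained by grafting $G_1$ onto
  $E$ at $x$. The section $s_0$ makes $W(E)$ a scion of degree
  $m+2Q+1$. The construction commutes with $\Gamma_p$.

  Let $\phi:W(E)\to W(E')$ be an isomorphism of scions. Both sides
  contain the connected space $B_{G_1}$, and $\phi$ is the identity on
  its open subspace $s_0(D_0)$. So $\phi$ is the identity on $B_{G_1}$.
  Pruning this cell, we see that $E$ and $E'$ are isomorphic as rooted
  dessins.
\end{proof}

\section{Counting dessins of given genus}\label{countsec}

From now on we fix $\epsilon$ with $0<\epsilon\leq1/2$, and we always
assume that
\begin{equation}\label{genuseq}
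     0\;\leq\;g\;\leq\;(1/2-\epsilon)\,d.
\end{equation}
All statements about large $d$ are uniform in $g$.

The {\em mass} of a set of isomorphism classes is the sum of
$1/|\Aut|$ over its elements. Equivalences preserve the mass. If each
dessin in a set $\mathcal{S}$ admits at least (resp.\ at most) $N$
markings of a certain kind, then the mass of the marked dessins is at
least (resp.\ at most) $N\mass(\mathcal{S})$. A dessin of degree $d$ has
at most $d$ automorphisms. So for $\mathcal{S}\subset\DD(d,g)$ we have
\begin{equation}\label{masseq}
   \mass(\mathcal{S})\;\leq\;|\mathcal{S}|\;\leq\;d\cdot\mass(\mathcal{S}).
\end{equation}
We write $M(d,g)$ for the mass of $\DD(d,g)$.

We draw a dessin with the poles as black vertices and the zeros as white
vertices. The faces then correspond to the points above $1$. A point of
ramification index $e$ gives a face with $2e$ sides. There are $d$
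corners of either color. The first lemma is a simple analogue of the
bounded ratio lemma of Budzinski and Louf \cite{BL}.

\begin{lem}\label{ratiolem}
  There is a constant $C=C(\epsilon)>1$ such that, for $d$ large and all
  $j\geq0$,
  \[
       M(d+j,g)\;\leq\;C^j\,M(d,g).
  \]
\end{lem}

\begin{proof}
  Condition \eqref{genuseq} persists if we increase $d$, so we may take
  $j=1$. Put $N=\lceil3/\epsilon\rceil$ and suppose that $d\geq N$. A
  dessin in $\DD(d+1,g)$ has $d+3-2g\geq2\epsilon(d+1)$ points above
  $0,1,\infty$. At most $3(d+1)/N\leq\epsilon(d+1)$ of them have
  ramification index $>N$. The three branch points play symmetric
  roles. Hence the mass of the pairs consisting of such a dessin and a
  face of index $\leq N$ is at least $\epsilon(d+1)M(d+1,g)/3$.

  Orient the edges from black to white. A face of index $e\leq N$ lies
  to the left of $e$ edges and to the right of $e$ edges. These two sets
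  of edges are different, for otherwise there would be no other face,
  and $e=d+1$. So there is an edge which has the given face on its left
  and a different face on its right. If we delete this edge, we obtain a
  dessin in $\DD(d,g)$ with a marked black corner. Together with $e$,
  this marked dessin determines the original pair: the deleted edge ends
  $2e-1$ steps further along the boundary of the face. Therefore there
  are at most $NdM(d,g)$ pairs, and we may take $C=3N/\epsilon$.
\end{proof}

\begin{lem}\label{polelem}
  Put $\gamma=1/(16C)$. For $d$ large, the mass of the dessins in
  $\DD(d,g)$ with fewer than $\gamma d$ simple poles is at most
  $2^{-\gamma d}M(d,g)$.
\end{lem}

\begin{proof}
  Call this mass $\mu$, and put $j=\lceil\gamma d\rceil\leq2\gamma d$.
  Given such a dessin, choose $j$ distinct white corners. In each of
  them attach a new edge which ends in a new black vertex. We obtain a
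  dessin in $\DD(d+j,g)$ with fewer than $2j$ simple poles, $j$ of which
  are marked. The construction can be reversed. By Lemma \ref{ratiolem},
  \[
     \mu\binom{d}{j}\;\leq\;\binom{2j}{j}M(d+j,g)\;\leq\;(4C)^jM(d,g).
  \]
  Since $\binom dj\geq(d/j)^j\geq(8C)^j$, the lemma follows.
\end{proof}

\section{The fixed points of an element of $\Gamma_p$}\label{fixsec}

Let $F_m$ be the fixed field of the kernel of the action of $\Gamma_p$
on the isomorphism classes of rooted planar dessins of degree $\leq m$.
This is a finite Galois extension of $\QQ_p$.

\begin{thm}\label{fixthm}
  Let $0<\eta<1$. There are constants $c_1>0$ and $d_0$, depending only
  on $p$, $\epsilon$ and $\eta$, with the following property. Let
  $d\geq d_0$ and $g\leq(1/2-\epsilon)d$. Let $\sigma\in\Gamma_p$ act
  nontrivially on $F_m$, for some $m\leq c_1\log d$. Then $\sigma$ has
  at most
  \[
       \exp(-d^{1-\eta})\cdot|\DD(d,g)|
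  \]
  fixed points in $\DD(d,g)$.
\end{thm}

\begin{proof}
  Put $\delta=\eta/(9\log C)$ and $c_1=\delta/(4p)$. Let $Q=p^s$ be the
  power of $p$ with $(\delta/p)\log d<Q\leq\delta\log d$. We use Section
  \ref{graftsec} with this $Q$, and we assume throughout that $d$ is
  large.

  By assumption, $\sigma$ moves a rooted planar dessin $E$ of degree
  $\leq Q/4$. Let $\WW$ be the finite set of scions $W(\sigma^iE)$,
  $i\in\ZZ$, taken up to isomorphism. By Proposition \ref{scionprop},
  $\sigma$ permutes $\WW$ without fixed points. In particular,
  $a:=|\WW|\geq2$. All elements of $\WW$ have the same degree $n\leq3Q$,
  and so
  \begin{equation}\label{costeq}
       C^n\;\leq\;d^{\eta/3}.
  \end{equation}
  In the rest of the proof, `cell' means `cell whose type lies in
  $\WW$'. By Lemma \ref{disjointlem}, distinct cells in a dessin of
  degree $\geq d$ are disjoint. Put $k=\lfloor d^{1-\eta/2}\rfloor$.

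  We first show that almost all dessins have at least $k$ cells. Let
  $\mathcal{S}\subset\DD(d,g)$ be the set of dessins with at least
  $\gamma d$ simple poles and fewer than $k$ cells. By Proposition
  \ref{depthprop}, the number of simple poles which are not shallow is
  at most
  \[
       \frac{3\,d\log_pd}{sQ-3}.
  \]
  This is $o(d)$, because $Q>(\delta/p)\log d$ and $s\to\infty$. So
  every $Y\in\mathcal{S}$ has at least $\gamma d/2$ shallow poles. Choose
  $k$ of them, and graft one fixed element of $\WW$ at each. We obtain a
  dessin $Y'\in\DD(d+k(n-1),g)$ with $k$ marked cells. Any other cell of
  $Y'$ is disjoint from the marked ones, and is therefore a cell of $Y$.
  Hence $Y'$ has fewer than $2k$ cells. Pruning recovers $Y$ and the
  chosen poles. Using Lemma \ref{ratiolem} we get
  \[
     \mass(\mathcal{S})\Big(\frac{\gamma d}{2k}\Big)^k
       \;\leq\;\binom{2k}{k}M\big(d+k(n-1),g\big)\;\leq\;(4C^n)^kM(d,g).
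  \]
  By \eqref{costeq} we have $8kC^n/(\gamma d)\leq1/2$. It follows that
  $\mass(\mathcal{S})\leq2^{-k}M(d,g)$.

  Next we consider a dessin $Y\in\DD(d,g)$ with $l\geq k$ cells. Pruning
  all of them gives a dessin $H$ with a set $X$ of $l$ shallow poles. We
  call $(H,X)$ the {\em core} of $Y$. For a map $\chi:X\to\WW$, let
  $H(\chi)\in\DD(d,g)$ be the dessin obtained by grafting $\chi(x)$ at
  $x$, for all $x\in X$. The dessin $H(\chi)$ has no cells apart from
  the $l$ grafted ones. Indeed, a further cell would be disjoint from
  these, and so it would give a further cell of $Y$. Therefore the
  dessins with core $(H,X)$ are exactly the $H(\chi)$, and the
  isomorphisms $H(\chi)\to H(\chi')$ correspond to the automorphisms of
  $(H,X)$ which carry $\chi$ to $\chi'$. It follows that the mass of a
  set of dessins with core $(H,X)$ is the number of maps $\chi$ giving
  rise to it, divided by $|\Aut(H,X)|$. There are $a^l$ maps $\chi$ in
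  all.

  Suppose that $\sigma$ fixes $H(\chi)$. Since $\sigma$ preserves $\WW$,
  it carries cells to cells. Hence there is an isomorphism
  $\alpha:(\sigma H,\sigma X)\to(H,X)$ such that
  \begin{equation}\label{chieq}
       \chi(\pi(x))\;=\;\sigma(\chi(x))\qquad\text{for all }x\in X,
  \end{equation}
  where $\pi$ is the permutation $x\mapsto\alpha(\sigma x)$ of $X$.
  There are at most $d$ choices for $\alpha$. Since $\sigma$ has no fixed
  point in $\WW$, equation \eqref{chieq} shows that $\pi$ has no fixed
  point in $X$. So $\pi$ has at most $l/2$ cycles. Moreover, $\chi$ is
  determined by its value at one point of each cycle. We conclude that at
  most $d\,a^{l/2}$ maps $\chi$ give a dessin fixed by $\sigma$. Among
  the dessins with core $(H,X)$, the fixed ones therefore have relative
  mass at most $d\,a^{-l/2}\leq d\,2^{-k/2}$.

  We sum over all cores, and add the contributions of $\mathcal{S}$ and
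  of Lemma \ref{polelem}. By \eqref{masseq}, the number of fixed points
  is at most
  \[
     d\,\big(2^{-\gamma d}+2^{-k}+d\,2^{-k/2}\big)\,|\DD(d,g)|.
  \]
  For large $d$ this is smaller than the stated bound. None of the
  conditions imposed on $d$ depends on $\sigma$ or on $g$.
\end{proof}

\begin{cor}\label{fixcor}
  Fix a prime $p$, a positive integer $N$ and a number $0<\eta<1$. Fix
  also an element $\sigma\neq1$ of $\Gamma_p$. For $d$ large and
  $g\leq(1/2-\epsilon)d$, each of the following conditions holds for at
  most a proportion $\exp(-d^{1-\eta})$ of $\DD(d,g)$.
  \begin{itemize}
  \item[(i)] The dessin is fixed by $\sigma$.
  \item[(ii)] The field of moduli has degree $\leq N$.
  \item[(iii)] The field of moduli is abelian over $\QQ$.
  \item[(iv)] The field of moduli is at most tamely ramified at $p$.
  \end{itemize}
\end{cor}

\begin{proof}
  The group $\Gal(\Qb/\QQ)$ acts faithfully on plane trees
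  \cite{Schneps}. So $\sigma$ moves a dessin given by a polynomial $P$.
  A tree has a leaf, hence $1/P$ or $1/(1-P)$ has a simple pole. Thus
  $\sigma$ acts nontrivially on some $F_m$, and (i) follows from Theorem
  \ref{fixthm}. The other statements follow from (i), for a suitable
  $\sigma$. For (ii) take the $N!$-th power of an element of infinite
  order. For (iii) take a nontrivial commutator, and for (iv) a
  nontrivial element of the wild inertia group.
\end{proof}

\section{The size of the Galois orbits}\label{orbitsec}

In this section we take $p=2$ and prove the main result (Theorem
\ref{orbitthm}). In view of Theorem \ref{fixthm}, what we need is a
lower bound for the degree of $F_m$.

The argument runs as follows. Let $T$ be the maximal tamely ramified
extension of $\QQ_2$. Its value group is $\ZZ_{(2)}$, the group of
rational numbers with odd denominator. We construct plane trees over $T$
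whose vertices have prescribed valuations (Lemma \ref{treelem}). Each
tree gives a principal unit of $T$ which has an eighth root in $F_m$
(Lemma \ref{rootlem}). We then find very many trees for which these
units lie at different distances from $1$ (Lemma \ref{manylem}). Such
units are independent, and Kummer theory gives the bound.

\begin{defn}
  A sequence of positive integers $\mathbf{Q}=(Q_1<\cdots<Q_j)$ is
  {\em admissible} if
  \[
     Q_i\equiv2\bmod4\ \text{ for all }i,\qquad
     Q_j-Q_1\equiv4\bmod8,\qquad Q_j\leq2Q_1.
  \]
  We put $a_i=1+Q_1+\cdots+Q_i$ and
  \[
      \nu(\mathbf{Q})\;=\;\sum_{i=1}^{j-1}\frac{Q_{i+1}-Q_i}{a_i}.
  \]
  We call $a_j$ the {\em degree} of $\mathbf{Q}$.
\end{defn}

The $a_i$ are odd and larger than $Q_1$. The numerators in
$\nu(\mathbf{Q})$ are divisible by $4$, and their sum is $Q_j-Q_1$.
Therefore
\begin{equation}\label{nueq}
     0<\nu(\mathbf{Q})<1,\qquad \nu(\mathbf{Q})\notin8\,\ZZ_{(2)}.
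\end{equation}

\begin{lem}\label{treelem}
  Let $\mathbf{Q}$ be admissible. There are distinct elements
  $u_1,\ldots,u_j\in T^\times$ such that $v(u_1/u_j)=\nu(\mathbf{Q})$ and
  \[
       P(z)\;=\;z\prod_{i=1}^j(1-z/u_i)^{Q_i}
  \]
  is a dessin.
\end{lem}

\begin{proof}
  We first treat the ratios $y_i=u_i/u_{i+1}$ as variables, and we put
  $\Lambda=\ZZ_2[[y_1,\ldots,y_{j-1}]]$. Apart from its multiple zeros,
  $P$ has $j$ critical points. They are the solutions of
  $1+\sum_lQ_lz/(z-u_l)=0$. Fix $i$ and substitute $z=u_ix$, with
  $x=1-Q_i\xi$. The equation becomes
  \[
     \xi\,\Big(1+\sum_{l<i}\frac{Q_l\,x}{x-u_l/u_i}
        -\sum_{l>i}\frac{Q_l\,(u_i/u_l)\,x}{1-(u_i/u_l)\,x}\Big)\;=\;x.
  \]
  The ratios which occur here are nonconstant monomials in the $y_l$.
  After clearing denominators we obtain a polynomial equation for $\xi$
  over $\Lambda$. It reduces to $\xi=1$ modulo the maximal ideal, since
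  all $Q_l$ are even. By Hensel's lemma it has a solution
  $\xi_i\in\Lambda^\times$. Then $x_i=1-Q_i\xi_i$ is a unit as well. The
  corresponding critical value is
  \[
     V_i\;=\;P(u_ix_i)\;=\;
       u_i\prod_{l<i}(u_i/u_l)^{Q_l}\cdot Q_i^{Q_i}\cdot E_i,
       \qquad E_i\in\Lambda^\times.
  \]
  Since $v(Q_i^{Q_i})=Q_i$, the condition $V_{i+1}=V_i$ takes the form
  \begin{equation}\label{yeq}
      y_i^{a_i}\;=\;2^{\,Q_{i+1}-Q_i}\,U_i,\qquad U_i\in\Lambda^\times.
  \end{equation}

  The residue field of $\Lambda$ is $\FF_2$ and $a_i$ is odd, so $U_i$
  has an $a_i$-th root $U_i^{1/a_i}\in\Lambda^\times$. Choose an $a_i$-th
  root $\pi_i$ of $2^{\,Q_{i+1}-Q_i}$. The $\pi_i$ generate a finite
  extension $K\subset T$ of $\QQ_2$. Let $\mathfrak{m}$ be the maximal
  ideal of its ring of integers. The map
  $y\mapsto(\pi_iU_i^{1/a_i}(y))_i$ is a contraction of
  $\mathfrak{m}\times\cdots\times\mathfrak{m}$. Its fixed point is a
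  solution of \eqref{yeq} with $v(y_i)=(Q_{i+1}-Q_i)/a_i$. Finally we
  choose $u_1\in K^\times$ such that $V_1=1$. The points $u_ix_i$ have
  distinct absolute values, so they are all the $j$ critical points
  mentioned above. Each of them has critical value $1$.
\end{proof}

The device of extracting roots by composing a cover with power maps goes
back to Anderson and Ihara \cite{AI}.

\begin{lem}\label{rootlem}
  In the situation of Lemma \ref{treelem}, suppose that $m\geq16a_j$.
  Then $1-u_1/u_j$ has an eighth root in $F_m$.
\end{lem}

\begin{proof}
  Let $\theta\in\Qb_2$ be an eighth root, and note that $\theta\neq0,1$.
  Put
  \[
     h_1(z)=u_j(1-z^8),\qquad h_2(z)=\theta+(1-\theta)z^2,\qquad
     P^*=P\circ h_1\circ h_2.
  \]
  The finite critical value $u_j$ of $h_1$ is a zero of $P$. The finite
  critical value $\theta$ of $h_2$ is a zero of $P\circ h_1$, because
  $h_1(\theta)=u_1$. Hence $P^*$ is a dessin of degree $16a_j$. It has a
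  simple zero at $z=1$, so $(1/P^*,1)$ is a rooted planar dessin.

  Let $\sigma\in\Gamma_2$ act trivially on $F_m$. Then
  $\sigma(P^*)=P^*\circ\phi$ for a M\"obius transformation $\phi$ with
  $\phi(1)=1$. The point $\infty$ is the only pole of either polynomial,
  so $\phi$ is affine. Both polynomials are even, so the barycenter of
  their zeros is $0$, and $\phi(0)=0$. It follows that $\phi$ is the
  identity and $\sigma(P^*)=P^*$. The zeros of $P^*$ of multiplicity
  $8Q_j$ are exactly the two square roots of $\theta/(\theta-1)$.
  Therefore $\sigma(\theta)=\theta$.
\end{proof}

\begin{lem}\label{manylem}
  There is an absolute constant $c_2>0$ such that, for every large
  integer $J$, the function $\nu$ takes at least $2^{\,c_2J/\log J}$
  different values on the admissible sequences of degree $\leq800J^2$.
\end{lem}

\begin{proof}
  Put $q=100J+2$ and $j=4J+1$. Let $Q_1<\cdots<Q_{2J}$ be any $2J$ of the
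  $4J$ numbers $q,\,q+4,\ldots,\,q+16J-4$. Put
  \[
       Q_{2J+i}\;=\;q+16J+12\,i,\qquad 1\leq i\leq2J,
  \]
  and choose $Q_j\in\{q+40J+4,\,q+40J+8\}$ such that
  $Q_j-Q_1\equiv4\bmod8$. All terms lie between $q$ and $3q/2$. So the
  sequence is admissible, of degree $\leq800J^2$.

  For $1\leq i\leq J$ put $b_i=a_{2J+2i-1}$. Then $b_i\equiv3\bmod4$. The
  sums of $2J$ distinct elements of $\{0,\ldots,4J-1\}$ are $4J^2+1$
  consecutive integers. Choose one initial block $Q_1,\ldots,Q_{2J}$ for
  each of these sums. As the block varies, every $b_i$ runs through
  $4J^2+1$ consecutive members of the progression $3\bmod4$, all of them
  at most $800J^2$. By the prime number theorem for this progression, at
  least a proportion $c_2/\log J$ of these are prime. By averaging, we
  may fix a block for which the set $I=\{\,i\mid b_i\text{ is prime}\,\}$
  has at least $c_2J/\log J$ elements.

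  Let $I'\subset I$. For every $i\in I'$, increase $Q_{2J+2i-1}$ by $4$
  and decrease $Q_{2J+2i}$ by $4$. This gives an admissible sequence
  $\mathbf{Q}(I')$ of the same degree. The only effect on the numbers
  $a_l$ is that $b_i$ is replaced by $b_i+4$, for $i\in I'$. The
  denominators in the sum $\nu(\mathbf{Q}(I'))$ are distinct and odd, and
  they are at most $1+6Jq$. Since $b_i>(2J+1)q$, the only multiple of
  $b_i$ which can occur among them is $b_i$ itself. It occurs if and only
  if $i\notin I'$. The numerators are positive and smaller than $b_i$.
  Hence, for $i\in I$, the number $\nu(\mathbf{Q}(I'))$ is integral at
  the prime $b_i$ if and only if $i\in I'$. So it determines $I'$.
\end{proof}

\begin{prop}\label{degreeprop}
  There is an absolute constant $c_3>0$ such that, for $m$ large,
  \[
       [F_m:\QQ_2]\;\geq\;\exp\exp\big(c_3\sqrt m/\log m\big).
  \]
\end{prop}

\begin{proof}
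  Put $J=\lfloor(m/12800)^{1/2}\rfloor$. The three lemmas give elements
  $w_1,\ldots,w_N$ of $T$, with $N\geq2^{\,c_2J/\log J}$, which have the
  following properties. Each $w_i$ has an eighth root in $F_m$. The
  numbers $\nu_i=v(w_i-1)$ are distinct and satisfy \eqref{nueq}.

  We claim that the $2^N$ products $\prod_{i\in I}w_i$, with
  $I\subset\{1,\ldots,N\}$, are distinct modulo eighth powers in
  $T^\times$. Let $w$ be the quotient of the products for two different
  subsets. Since the $\nu_i$ are distinct, $v(w-1)=\nu_i$ for some $i$.
  Suppose that $w=(1+x)^8$ with $x\in T$. Then $v(x)>0$. If
  $v(x)\geq1/4$, then $v(w-1)\geq2$. If $v(x)<1/4$, then
  $v(w-1)=8v(x)\in8\ZZ_{(2)}$. Both cases contradict \eqref{nueq}, and
  the claim is proved.

  Let $T'=T(\mu_8)$. The kernel of the map from
  $T^\times/(T^\times)^8$ to $T'^\times/(T'^\times)^8$ is
  $H^1(\Gal(T'/T),\mu_8)$. Its order $h$ is finite and independent of
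  $m$. By Kummer theory,
  \[
       [F_m:\QQ_2]\;\geq\;[F_mT':T']\;\geq\;2^N/h.
  \]
  This gives the stated bound.
\end{proof}

\begin{thm}\label{orbitthm}
  For every $\epsilon>0$ there are constants $c>0$ and $d_0$ such that
  the following holds. Let $d\geq d_0$ and $0\leq g\leq(1/2-\epsilon)d$,
  and put
  \[
      L\;=\;\exp\exp\Big(c\,\frac{\sqrt{\log d}}{\log\log d}\Big).
  \]
  \begin{itemize}
  \item[(a)] The group $\Gal(\Qb/\QQ)$ has at most $|\DD(d,g)|/L^2$
    orbits on $\DD(d,g)$.
  \item[(b)] At most a proportion $1/L$ of the dessins in $\DD(d,g)$ have
    a field of moduli of degree less than $L$.
  \end{itemize}
\end{thm}

\begin{proof}
  It suffices to prove (a) for the subgroup $\Gamma_2$. We apply Theorem
  \ref{fixthm} with $p=2$, $\eta=1/2$ and $m=\lfloor c_1\log d\rfloor$.
  By Burnside's lemma, the number of orbits of $\Gamma_2$ is the average
  number of fixed points of $\sigma\in\Gamma_2$, with respect to the Haar
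  measure. The elements which act trivially on $F_m$ have measure
  $1/[F_m:\QQ_2]$. Theorem \ref{fixthm} applies to all the others. So the
  number of orbits is at most
  \[
       \Big(\frac{1}{[F_m:\QQ_2]}+\exp(-\sqrt d)\Big)\cdot|\DD(d,g)|.
  \]
  By Proposition \ref{degreeprop}, the first factor is at most $1/L^2$ if
  $c$ is small enough and $d$ is large. This proves (a). The orbits of
  size less than $L$ therefore contain at most $|\DD(d,g)|/L$ dessins in
  all, which is (b).
\end{proof}

\end{document}
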